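\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Rooted Maps and Random Band Matrices]{Rooted Maps and the Localization Length of Random Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the fact that the block Toda flows preserve volume, we show that the generating series for rooted maps determines exactly the localization length of the one-dimensional Gaussian block band matrix, at every band width and every energy. Orientable maps govern the Hermitian case and locally orientable maps govern the real symmetric case. For large band width we obtain the localization length with its sharp constant throughout the bulk, as predicted by Fyodorov and Mirlin. At the spectral edge, we show that the divergent series built from the map asymptotics constants $t_g$ and $p_g$ sum to solutions of the Painlev\'e I and Riccati equations which have no poles in a closed half-plane and which give the limiting density of states.
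\end{abstract}

\maketitle

\section{Introduction}

A map is a connected graph drawn on a closed surface so that every face is an open disc. It is rooted when an edge is distinguished, together with one of its ends and one of its sides. The surface has type $g\in\{0,\frac12,1,\dots\}$ when its Euler characteristic is $2-2g$. We speak of locally orientable maps when orientable and non-orientable surfaces are both allowed.

Let $T_g(n)$ and $P_g(n)$ count the rooted maps with $n$ edges on the orientable and on the non-orientable surface of type $g$. Bender and Canfield \cite{BC} proved that
\[ T_g(n)\sim t_g\,n^{5(g-1)/2}12^n,\qquad P_g(n)\sim p_g\,n^{5(g-1)/2}12^n. \]
Counts and constants are taken to be zero when the surface does not exist. The formal series
\[ u(z)=-\sum_{g\ge0}2^{g-2}\,\Gamma\!\left(\tfrac{5g-1}{2}\right)t_g\,z^{\frac{1-5g}{2}},\qquad
v(z)=\sum_{g>0}2^{g-2}\,\Gamma\!\left(\tfrac{5g-3}{2}\right)p_g\,z^{\frac{3-5g}{2}} \]
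satisfy
\begin{equation}\label{ODE}
u^2-\tfrac16u''=z,\qquad 2v'-v^2+3u=0.
\end{equation}
The first equation comes from the work of Bender, Gao and Richmond \cite{BGR} and of Garoufalidis, L\^e and Mari\~no \cite{GLM}. The second was conjectured by Garoufalidis and Mari\~no \cite{GM} and proved by Carrell \cite{Ca}, starting from the real symmetric matrix integral for locally orientable maps.

Sums over all surfaces, such as $u$ and $v$, diverge, and one would like to know what they represent. We show that they are spectral quantities of a random band matrix. This leads to an exact solution of the localization problem for that matrix.

Fix $N\ge1$ and $\be\in\{1,2\}$. Matrices are real if $\be=1$ and complex if $\be=2$. Let $A_\ell,B_\ell$, $\ell\in\mathbb{Z}$, be independent $N\times N$ matrices, where $A_\ell$ is self-adjoint with density proportional to $e^{-\be\Tr A^2/4}$ and $B_\ell$ has density proportional to $e^{-\be\Tr BB^*/2}$. The Gaussian block band matrix, a case of Wegner's orbital model \cite{We}, is the operator
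\[ (H\psi)(\ell)=B_{\ell-1}^*\psi(\ell-1)+A_\ell\psi(\ell)+B_\ell\psi(\ell+1). \]
Its density of states is the measure $\rho$, of mass $N$, given by $\rho(\phi)=\bbE\Tr\phi(H)_{00}$, where subscripts select blocks. If $H\psi=E\psi$, then $(\psi(\ell),B_{\ell-1}^*\psi(\ell-1))$ is propagated by the transfer matrices
\[ X_\ell=\begin{pmatrix}B_\ell^{-1}(E-A_\ell)&-B_\ell^{-1}\\ B_\ell^*&0\end{pmatrix}, \]
whose Lyapunov exponents are $\pm\ga_1,\dots,\pm\ga_N$ with $\ga_1\ge\dots\ge\ga_N\ge0$. Write $\ga(E)=\ga_N$. The localization length is $1/\ga(E)$ blocks, or $N/\ga(E)$ sites.

The simulations of Casati, Molinari and Izrailev \cite{CMI} and the supersymmetric calculation of Fyodorov and Mirlin \cite{FM} predict a localization length of order $N^2$ sites. The coefficient should be proportional to the square of the semicircle density and, following Efetov and Larkin \cite{EL}, to $\be$. Upper bounds with exponents $8$, $7$ and $4$ were proved in \cite{Sc}, \cite{PSSS} and \cite{CS,CPSS}. Drogin \cite{Dr} reached the exponent $2$, which is optimal by the delocalization theorems of Yau and Yin \cite{YY} and of Erd\H{o}s and Riabov \cite{ER}. These works do not identify the constant. Shapiro \cite{Sh} studied the variant with $A_\ell=0$ at the single energy $E=0$, where the problem reduces to products of Ginibre matrices.

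Put $M_g(n)=T_g(n)$ and $c_g=t_g$ if $\be=2$, and put $M_g(n)=T_g(n)+P_g(n)$ and $c_g=t_g+p_g$ if $\be=1$. For $z$ in the upper half-plane $\bbC_+$ let
\[ Z(z,y)=\bbE\prod_{j=1}^N(z-\alpha_j)^{-\be y/2}, \]
where $\alpha_1,\dots,\alpha_N$ are the eigenvalues of a single block $A$ and the powers are principal. This is the usual matrix integral for maps, with weight $y$ per vertex. It extends to an entire function of $(z,y)$. Our main result is the following.

\begin{thm}\label{Main}
For every $N\ge1$ and every real $E$,
\[ \ga(E)=\frac1\be\,\frac{\del}{\del y}\log\left(\im\frac{\del_zZ(E,y)}{Z(E,y)}\right)\bigg|_{y=N}. \]
The moments of the localization length count rooted maps: for every $n\ge0$,
\[ \int E^{2n}\,\frac{\rho(dE)}{\ga(E)}=\be\sum_gM_g(n)\,N^{n+2-2g}. \]
\end{thm}

For $n=0$ this says that the localization length, averaged over all states, is exactly $\be N^2$ sites. We also obtain the predicted law at each fixed energy in the bulk.

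\begin{thm}\label{Bulk}
Uniformly for $x$ in compact subsets of $(-\sqrt{12},\sqrt{12})$,
\[ \lim_{N\to\infty}\frac{1}{N\ga(x\sqrt N)}=\frac{\be\,(12-x^2)}{9}. \]
\end{thm}

The semicircle density here is $\sqrt{12-x^2}/6\pi$. Its product with $(12-x^2)/9$ has as even moments Tutte's numbers $T_0(n)=\frac{2\cdot3^n}{(n+1)(n+2)}\binom{2n}{n}$, so the Fyodorov--Mirlin law is the planar term of Theorem~\ref{Main}. At the edge of the spectrum all surfaces contribute.

\begin{thm}\label{Edge}
The equations \eqref{ODE} have solutions $U,V$ with the following properties. They are holomorphic in a neighbourhood of the closed upper half-plane, and have asymptotic expansions $u,v$ as $z\to\infty$ in every sector $\delta\le\arg z\le\pi-\delta$. The functions $\varrho_2=\frac1\pi\im U$ and $\varrho_1=\frac1\pi\im(U+V')$ are non-negative on $\bbR$, and
\[ \int_\bbR e^{sz}\varrho_\be(z)\,dz=\sum_g2^{g-2}c_g\,s^{(5g-3)/2}\qquad(s>0). \]
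Let $\kappa=(2N^2)^{2/5}$ and, for a bounded interval $I$, let $I_N=\{\sqrt{12N}\,e^{z/2\kappa}:z\in I\}$. Then as $N\to\infty$,
\[ \frac{2N}{\kappa}\,\rho(I_N)\to\int_I\varrho_\be(z)\,dz,\qquad
\int_{I_N}\frac{\rho(dE)}{\ga(E)}\to\be\int_I\int_z^\infty\varrho_\be(w)\,dw\,dz. \]
\end{thm}

Thus the mean localization length in an edge window has order $N^{6/5}$ sites, with a constant given by \eqref{ODE}. These edge scales were found by Sodin \cite{So}, who described the limiting measure for a different band ensemble by a sum over diagrams. Our proofs use the Gaussian law of $H$ exactly, and we make no claim about other ensembles.

The scalar case $N=1$ has a long history. Exact densities of states for such chains are due to Dyson \cite{Dy}, Duy and Shirai \cite{DS} and Spohn \cite{Sp}. Nakano, Trinh and Trinh \cite{NTT} showed, using the Dumitriu--Edelman model, that the spectral measure is a Dirichlet process. Aggarwal \cite{Ag} combined localization with Moser's description \cite{Mo} of eigenvectors under the Toda flow. For $N=1$ the Thouless formula gives $\ga$ in terms of $\rho$, but for $N>1$ it gives only $\ga_1+\dots+\ga_N$.

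In Section 2 we prove that the block Toda flows preserve volume and deduce an exact identity for eigenvectors. In Section 3 we identify the spectral measure of the half-line matrix as a gamma process and express its mean in terms of maps. Sections 4, 5 and 6 contain the proofs of Theorems~\ref{Main}, \ref{Bulk} and \ref{Edge}.

\section{Block Tridiagonal Matrices and the Toda Flows}

Let $H_J$ be the restriction of $H$ to an interval $J$, and let $H_L=H_{[1,L]}$. Let $\mathcal S$ be the real vector space of self-adjoint matrices with $L\times L$ blocks, and let $\mathcal T$ be the subspace of block tridiagonal ones. For a block matrix $X$ put $\eps X=\frac12(X_+-X_-)$, where $X_+$ and $X_-$ are its strictly upper and strictly lower block triangular parts.

\begin{thm}\label{Flow}
Let $f$ be a real polynomial and write $F=f(H_L)$. The equations
\[ \dot H_L=[\eps F,H_L],\qquad \dot B_0=\tfrac12B_0F_{11},\qquad \dot B_L=-\tfrac12F_{LL}B_L \]
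define a flow on the triples $(B_0,H_L,B_L)$ with $H_L\in\mathcal T$. It preserves Lebesgue measure and the eigenvalues of $H_L$. If $\psi$ is a unit eigenvector for a simple eigenvalue $\la$, then in time $t$ the numbers $|B_0\psi(1)|^2$ and $|B_L^*\psi(L)|^2$ are multiplied by $e^{tf(\la)}$ and $e^{-tf(\la)}$ respectively.
\end{thm}

\begin{proof}
Let $\mathcal DX=[X,H_L]$, and let $\mathcal F$ be the derivative of $X\mapsto f(X)$ at $H_L$. The operators $\mathcal D,\eps,\mathcal F$ are symmetric for the inner product $\re\Tr X^*Y$. The first two exchange self-adjoint and skew-adjoint matrices, while $\mathcal F$ preserves $\mathcal S$. Hence $\mathcal C=\mathcal D\eps-\eps\mathcal D$ is an antisymmetric operator on $\mathcal S$.

If $j-i\ge2$, then $(\mathcal DX)_{ij}$ involves only blocks of $X_+$, on which $\eps$ acts as $\frac12$. So $(\mathcal CX)_{ij}=0$, and $\mathcal C$ maps $\mathcal S$ into $\mathcal T$. Since $\mathcal DF=0$, we have $\dot H_L=\mathcal CF\in\mathcal T$. The matrix $\eps F$ is skew-adjoint, so $H_L$ evolves by unitary conjugation. The other two equations are linear, and the flow exists for all time.

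Differentiating $[f(H_L),H_L]=0$ gives $\mathcal D\mathcal FY=[Y,F]$. The derivative of $\dot H_L$ in a direction $Y\in\mathcal T$ is therefore
\[ [\eps F,Y]+\mathcal D\eps\mathcal FY=[\eps F,Y]+\mathcal C\mathcal FY+\eps[Y,F]. \]
We compress each of these three operators to $\mathcal T$ and take its trace. The first is antisymmetric and contributes zero. The second maps $\mathcal S$ into $\mathcal T$, so it contributes its trace on $\mathcal S$. This is zero because $\mathcal C$ is antisymmetric and $\mathcal F$ is symmetric. The third has zero diagonal blocks, and its block $(\ell,\ell+1)$ depends on the coordinate $Y_{\ell,\ell+1}$ through
\[ \tfrac12\left(Y_{\ell,\ell+1}F_{\ell+1,\ell+1}-F_{\ell\ell}Y_{\ell,\ell+1}\right). \]
It contributes
\[ \frac{\be N}{2}\sum_{\ell=1}^{L-1}\left(\Tr F_{\ell+1,\ell+1}-\Tr F_{\ell\ell}\right)=\frac{\be N}{2}\left(\Tr F_{LL}-\Tr F_{11}\right). \]
The equations for $B_0$ and $B_L$ contribute the opposite amount, so the vector field has divergence zero.

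Finally, an eigenvector evolves by $\dot\psi=(\eps F)\psi$. Using $F\psi=f(\la)\psi$ we get
\[ \dot\psi(1)=\tfrac12(f(\la)-F_{11})\psi(1),\qquad \dot\psi(L)=-\tfrac12(f(\la)-F_{LL})\psi(L). \]
So $B_0\psi(1)$ has derivative $\frac12f(\la)B_0\psi(1)$, and $B_L^*\psi(L)$ has derivative $-\frac12f(\la)B_L^*\psi(L)$.
\end{proof}

Almost surely the $B_\ell$ are invertible and $H_L$ has distinct eigenvalues $\la_1<\dots<\la_{NL}$. The unit eigenvectors $\psi_i$ then have $\psi_i(1)\ne0$ and $\psi_i(L)\ne0$. Put
\[ a_i=\tfrac\be2|B_0\psi_i(1)|^2=r_ie^{x_i},\qquad b_i=\tfrac\be2|B_L^*\psi_i(L)|^2=r_ie^{-x_i}. \]

\begin{thm}\label{Conditional}
Given all the $\la_i$ and $r_i$, the variables $x_i$ are independent, and $x_i$ has density proportional to $\exp(-2r_i\cosh x)$.
\end{thm}

\begin{proof}
The density of $(B_0,H_L,B_L)$ is proportional to
\[ \exp\Big(-\tfrac\be4\sum_i\la_i^2\Big)\exp\Big(-\sum_i2r_i\cosh x_i\Big). \]
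Without the second factor this measure is invariant under the flows, which fix $\la$ and $r$ and translate $x$ by $t(f(\la_i))_i$. Divide the conditional law of $x$ by the second factor. For almost every $(\la,r)$ we obtain a locally finite measure which is invariant under translation by $(f(\la_i))_i$ for all $f$ with rational coefficients. These vectors are dense because the $\la_i$ are distinct. So the measure is a multiple of Lebesgue measure.
\end{proof}

Define a measure $\sigma_L$ by $\sigma_L(\phi)=\bbE\Tr\phi(H_L)_{11}$.

\begin{cor}\label{Identity}
For every bounded Borel function $\phi$,
\[ \bbE\Tr\phi(H_L)=\sigma_L(\phi)+\be N\,\bbE\sum_i\phi(\la_i)\,|\psi_i(1)|^2\log\frac{|\psi_i(1)|}{|\psi_i(L)|}. \]
\end{cor}

\begin{proof}
By symmetry and integration by parts,
\[ \bbE\left[a_i\log(a_i/b_i)\mid\la,r\right]=\bbE\left[x_i\cdot2r_i\sinh x_i\mid\la,r\right]=1. \]
The negative part of $a_i\log(a_i/b_i)$ is at most $b_i$, so this variable is integrable. On the other hand, given $H_L$ we have $a_i=G|\psi_i(1)|^2$ and $b_i=G'|\psi_i(L)|^2$, where $G,G'$ are independent gamma variables of shape $\be N/2$. Since $\bbE[G\log(G/G')]=1$,
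\[ \bbE\left[a_i\log(a_i/b_i)\mid H_L\right]=|\psi_i(1)|^2\left(1+\be N\log\frac{|\psi_i(1)|}{|\psi_i(L)|}\right). \]
Multiply both identities by $\phi(\la_i)$, sum over $i$ and take expectations.
\end{proof}

\section{Spectral Measures and Rooted Maps}

Let $H_+=H_{[1,\infty)}$. Almost surely $\sum\|B_\ell\|^{-1}$ diverges in both directions. By Carleman's criterion \cite[Chapter VII]{Be}, $H$ and $H_+$ are essentially self-adjoint on finitely supported sequences, so they are strong resolvent limits of their finite restrictions. Put
\[ \sigma(\phi)=\bbE\Tr\phi(H_+)_{11},\qquad \mu(\phi)=\tfrac\be2\Tr B_0\,\phi(H_+)_{11}B_0^*. \]
For bounded continuous $\phi$ we then have $\sigma_L(\phi)\to\sigma(\phi)$ and $L^{-1}\bbE\Tr\phi(H_L)\to\rho(\phi)$. Also $\mu_L=\sum a_i\delta_{\la_i}$ converges weakly to $\mu$ almost surely, and $\bbE\mu=\frac{\be N}{2}\sigma$. The measures $\rho$ and $\sigma$ are even, since $-H$ has the law of $H$.

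\begin{thm}\label{Gamma}
Let $\phi$ be either bounded and continuous or linear, with $\re\phi\ge0$. Then
\[ \bbE\,e^{-\mu(\phi)}=\exp\left(-\frac{\be N}{2}\int\log(1+\phi)\,d\sigma\right). \]
Thus $\mu$ is a gamma process: $\mu=\sum a\,\delta_\la$, where the pairs $(\la,a)$ form a Poisson process with intensity $\frac{\be N}{2}\sigma(d\la)\,a^{-1}e^{-a}da$.
\end{thm}

\begin{proof}
Let $t>0$. Integrating by parts in $x_i$ in Theorem~\ref{Conditional} gives
\[ \bbE\left[\big(a_i(1+t\phi(\la_i))-b_i\big)e^{-t\mu_L(\phi)}\,\Big|\,\la,r\right]=0. \]
The function $f=\phi/(1+t\phi)$ is bounded and continuous. Multiply by $f(\la_i)$ and sum. With $\mu_L'=\sum b_i\delta_{\la_i}$ we get
\[ \bbE\left[\mu_L(\phi)e^{-t\mu_L(\phi)}\right]=\bbE\left[\mu_L'(f)e^{-t\mu_L(\phi)}\right]. \]
Both $\mu_L(f)$ and $\mu_L(\phi)$ converge in $L^2$; for linear $\phi$ the latter does not depend on $L$. Up to errors tending to zero in $L^2$, we may therefore replace $\mu_L(\phi)$ by a function of the first third of the blocks and, by reflection, $\mu'_L(f)$ by a function of the last third. The right side factors in the limit, and
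\[ -\frac{d}{dt}\,\bbE e^{-t\mu(\phi)}=\frac{\be N}{2}\int\frac{\phi}{1+t\phi}\,d\sigma\cdot\bbE e^{-t\mu(\phi)}. \]
Solving this equation gives the formula, which is the Laplace functional of the stated process.
\end{proof}

For the rest of the paper maps are orientable if $\be=2$ and locally orientable if $\be=1$. Let $R_n(x,y)$ be the sum of $x^{\#\mathrm{faces}}y^{\#\mathrm{vertices}}$ over rooted maps with $n$ edges. A rooted map is labelled if its vertices carry integers which differ by at most one along each edge, the root vertex having label $0$. We need two known results.

\begin{thm}[Goulden and Jackson \cite{GJ} for $\be=1$; see \cite{LZ} for $\be=2$]\label{Integral}
As formal power series in $w$,
\[ \log\bbE\det(1-wA)^{-\be y/2}=\frac\be2\sum_{n\ge1}R_n(N,y)\frac{w^{2n}}{2n}. \]
\end{thm}

\begin{thm}[Chapuy, Marcus and Schaeffer \cite{CMS}, Chapuy and Do\l\k{e}ga \cite{CD}]\label{Labelled}
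The number of labelled one-face maps of type $g$ with $n$ edges is $\frac12(n+2-2g)M_g(n)$.
\end{thm}

\begin{thm}\label{Densities}
For $n\ge0$,
\begin{equation}\label{Moments}
\begin{aligned}
\int E^{2n}d\sigma&=\sum_gM_g(n)N^{n+1-2g},\\
\int E^{2n}d\rho&=\sum_g\frac{n+2-2g}{2}M_g(n)N^{n+1-2g}.
\end{aligned}
\end{equation}
The function $Z$ is entire, and $Z(z,N)\ne0$ for $\im z\ge0$. The measures $\sigma$ and $\rho$ have the real analytic densities
\begin{equation}\label{Dens}
\sigma(E)=\frac{2}{\pi\be N}\im\del_z\log Z(E,N),\qquad \rho(E)=\frac{2}{\pi\be}\im\del_y\del_z\log Z(E,N).
\end{equation}
\end{thm}

\begin{proof}
Apply Theorem~\ref{Gamma} to $\phi(x)=-x/z$ with $z$ on the positive imaginary axis. Then $-\mu(\phi)=\frac{\be}{2z}\Tr B_0A_1B_0^*$, and the Gaussian integral over $B_0$ gives $\det(1-A_1/z)^{-\be N/2}$. By analytic continuation,
\begin{equation}\label{Zsigma}
Z(z,N)=\exp\left(-\frac{\be N}{2}\int\log(z-x)\,\sigma(dx)\right)\qquad(z\in\bbC_+).
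\end{equation}
Comparing the expansion at infinity with Theorem~\ref{Integral} gives $N\int E^{2n}d\sigma=R_n(N,N)$. By Euler's formula this is the first line of \eqref{Moments}.

Wick's formula writes $\bbE\Tr(H^{2n})_{00}$ as a sum over gluings of a rooted $2n$-gon, with a matrix index at each vertex. The blocks containing these indices form a labelling, and each of the $n+1-2g$ vertices has $N$ indices available in its block. Theorem~\ref{Labelled} now gives the second line of \eqref{Moments}. Wick's formula also gives $\int E^{2n}d\rho\le(Cn)^n$ for $n\ge1$, where $C$ depends on $N$.

By duality $R_n$ is symmetric, so the second line of \eqref{Moments} reads $\int E^{2n}d\rho=\del_yR_n(N,N)$. By Theorem~\ref{Integral}, all Taylor coefficients at $w=0$ of
\[ \Delta(w)=\bbE\left[\det(1-wA)^{-\be N/2}\left(\Tr\log(1-wA)-\int\log(1-wx)\,\rho(dx)\right)\right] \]
therefore vanish. In the sector $|\arg w+\frac\pi2|\le\frac\pi3$, $|w|\le1$, we have $|1-wx|\ge\frac12$ for real $x$, and so $|\Delta^{(k)}(w)|\le C^{k+1}k!\,k^{k/2}$. Taylor's theorem with the best choice of $k$ gives $|\Delta(w)|\le Ce^{-c/|w|^2}$. The sector has opening greater than $\pi/2$, so $\Delta=0$ by the Phragm\'en--Lindel\"of principle. That is,
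\begin{equation}\label{Zrho}
\del_y\log Z(z,N)=-\frac\be2\int\log(z-x)\,\rho(dx)\qquad(z\in\bbC_+).
\end{equation}

For real $x$, translating the eigenvalues shows that $Z(x+i,y)$ is a constant times
\[ \int_{\bbR^N}\prod_{j<k}|\alpha_j-\alpha_k|^\be\prod_j(i-\alpha_j)^{-\be y/2}e^{-\be(\alpha_j+x)^2/4}\,d\alpha, \]
which is entire in $(x,y)$. By \eqref{Zsigma}, $Z(\cdot,N)$ has no zero in $\bbC_+$ and $\im(\del_zZ/Z)>0$ there. This inequality would fail just above a real zero, so there are no real zeros either. Differentiating \eqref{Zsigma} and \eqref{Zrho} and applying Stieltjes inversion gives \eqref{Dens}.
\end{proof}

\section{An Exact Formula for $\ga(E)$}

We now let $L\to\infty$ in Corollary~\ref{Identity}. In this section $N$ is fixed, $E$ lies in a fixed compact set, and constants do not depend on $L$ or $E$. We use the following consequence of the Carbery--Wright inequality \cite{CW}: if $Q\ne0$ is a polynomial of degree at most $d$ in independent Gaussian variables, then
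\begin{equation}\label{CW}
\bbE\log|Q|\ge\tfrac12\log\bbE|Q|^2-C_d.
\end{equation}
The next two propositions are of a standard kind (compare \cite{BL}), and we prove the versions that we need.

\begin{pro}\label{Transfer}
The function $\ga$ is continuous. If $Y_L^\circ$ is the upper left $N\times N$ block of $Y_L=X_L\cdots X_1$, then
\[ \bbE\left|L^{-1}\log\|(Y_L^\circ)^{-1}\|+\ga(E)\right| \]
is bounded and tends to zero as $L\to\infty$.
\end{pro}

\begin{proof}
The $X_\ell$ lie in the connected group $\mathcal G$ of matrices with $X^*\Omega X=\Omega$, where $\Omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. As the blocks vary, $X_\ell$ ranges over $\mathcal P\Omega$, where $\mathcal P$ is the block upper triangular subgroup. The set $\mathcal P\Omega\mathcal P$ consists of the elements with invertible lower left block. So $X_2X_1$ ranges over a dense subset of $\mathcal G$.

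Fix $k\le N$, and let matrices act on the $k$th exterior power, with norm $\|\cdot\|_k$. Call a $k$-vector isotropic if it is the wedge of a basis of an $\Omega$-isotropic subspace. By Witt's theorem $\mathcal G$ is transitive on such subspaces. Hence for isotropic unit $k$-vectors $\xi,\eta$, the polynomial $(\det B_1\det B_2)^k\langle\eta,X_2X_1\xi\rangle$ is not identically zero. By compactness and \eqref{CW},
\begin{equation}\label{Pair}
\bbE\log|\langle\eta,X_2X_1\xi\rangle|\ge-C.
\end{equation}

By the Cartan decomposition of $\mathcal G$, the top singular $k$-vectors of any $Y\in\mathcal G$ may be taken isotropic. For $Y,Y'\in\mathcal G$ and the appropriate singular vectors $\xi,\eta$,
\[ \|Y'X_2X_1Y\|_k\ge\|Y'\|_k\|Y\|_k\,|\langle\eta,X_2X_1\xi\rangle|. \]
So $\Lambda_L=\bbE\log\|Y_L\|_k$, which is subadditive, is also superadditive up to a constant. Therefore $|\Lambda_L-L(\ga_1+\dots+\ga_k)|\le C$. Each $\Lambda_L$ is continuous in $E$, and hence so is $\ga$.

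Let $\xi_0$ be the wedge of the first $k$ basis vectors. Then $\|Y_L\|_k\ge\|Y_L^\circ\|_k\ge|\langle\xi_0,Y_L\xi_0\rangle|$. Applying \eqref{Pair} to the last two factors of $Y_L$ and then to the first two gives $\bbE\log\|Y_L^\circ\|_k\ge\Lambda_{L-4}-C\ge\Lambda_L-C'$. By the subadditive ergodic theorem, $L^{-1}\log\|Y_L^\circ\|_k$ converges in $L^1$ to $\ga_1+\dots+\ga_k$, and its $L^1$ norm is bounded. The result follows from $\|(Y_L^\circ)^{-1}\|=\|Y_L^\circ\|_{N-1}/\|Y_L^\circ\|_N$.
\end{proof}

Let $J$ be a finite interval and let $\ell\in J$. The Schur complement formula gives
\[ \big((H_J-E)^{-1}\big)_{\ell\ell}=(A_\ell-D(E))^{-1}, \]
where $D(E)$ is self-adjoint and independent of $A_\ell$. Write $A_\ell=A^0+\theta$, where $A^0$ is traceless and $\theta$ is an independent Gaussian scalar with density $\varphi$. Let $\theta_j,e_j$ be the eigenvalues and unit eigenvectors of $D(E)-A^0$.

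\begin{pro}\label{Average}
Let $\la_i,\psi_i$ be the eigenvalues and unit eigenvectors of $H_J$, and let $\bbE_\ell$ be expectation over $A_\ell$. If $\Phi(E,e)\ge0$ depends on $e$ only through the line it spans, then
\[ \bbE_\ell\sum_i|\psi_i(\ell)|^2\,\Phi(\la_i,\psi_i(\ell))=\int_\bbR\bbE_\ell\sum_{j=1}^N\varphi(\theta_j)\,\Phi(E,e_j)\,dE. \]
\end{pro}

\begin{proof}
Fix $A^0$. The eigenvalue branches satisfy $d\la_i/d\theta=|\psi_i(\ell)|^2$. For all but finitely many $E$, some branch takes the value $E$ exactly when $\theta$ is one of the $\theta_j$, and then $\psi_i(\ell)$ is a multiple of $e_j$. Change variables from $\theta$ to $E=\la_i(\theta)$ on each non-constant branch.
\end{proof}

In particular, the measure $\phi\mapsto\bbE\Tr\phi(H_J)_{\ell\ell}$ has density
\begin{equation}\label{q}
\bbE\,q(D(E)),\qquad\text{where } q(D)=\bbE_\ell\Tr\varphi(D-A^0).
\end{equation}
Here $q(D)$ is the mean density of eigenvalues of $A-D$ at zero. It is positive, continuous and bounded by $N\|\varphi\|_\infty$.

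\begin{proof}[Proof of Theorem~\ref{Main}]
Take $J=[1,L]$ and $\ell=1$, and put $G=(H_{[2,L]}-E)^{-1}$. Then $D(E)=E+B_1G_{22}B_1^*$. Since $q$ is bounded, $\|G_{22}\|$ exceeds $s$ with probability at most $C/s$. Hence
\begin{equation}\label{logD}
\bbE\log(1+\|D(E)\|)\le C.
\end{equation}
By \eqref{q}, the densities of the $\sigma_L$ are bounded above and below by positive constants. In particular $\sigma(E)>0$.

An eigenvector of $H_L$ with eigenvalue $E$ satisfies $\psi(L)=K(E)\psi(1)$, where the matrix $K(E)=-G_{L2}B_1^*$ does not involve $A_1$. Its inverse sends $\psi(L)$ to $\psi(1)$ for solutions with $\psi(L+1)=0$. By reflection, $K(E)^{-1}$ has the law of $Y_{L-1}^\circ$. Let $\phi$ be continuous with compact support. Corollary~\ref{Identity} and Proposition~\ref{Average} give
\begin{equation}\label{Finite}
\bbE\Tr\phi(H_L)=\sigma_L(\phi)-\be N\int\phi(E)\,\bbE\sum_j\varphi(\theta_j)\log|K(E)e_j|\,dE.
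\end{equation}

We claim that $|Ke_j|$ may be replaced by $\|K\|$ at a bounded cost. If $e$ is a top right singular vector of $K$, then $\|K\|\ge|Ke_j|\ge\|K\|\,|e^*e_j|$. With $W=D(E)-A^0$, Vandermonde's formula gives
\[ \prod_j|e^*e_j|\prod_{i<j}|\theta_i-\theta_j|=|\det(e,We,\dots,W^{N-1}e)|. \]
The determinant is a polynomial in $A^0$. Its top degree part is non-zero, with an $L^2$ norm that depends on neither $D$ nor $e$. So its own $L^2$ norm is bounded below. By \eqref{CW} and \eqref{logD} we get $\bbE\sum_j\log(1/|e^*e_j|)\le C$, which proves the claim.

Divide \eqref{Finite} by $L$. Since $q$ is bounded, Proposition~\ref{Transfer} and \eqref{q} give
\[ L^{-1}\bbE\Tr\phi(H_L)=\be N\,\sigma_L(\ga\phi)+o(1). \]
Therefore $\rho(\phi)=\be N\sigma(\ga\phi)$. By continuity,
\begin{equation}\label{Ratio}
\ga(E)=\frac{\rho(E)}{\be N\,\sigma(E)}\qquad\text{for every }E.
\end{equation}
The two formulas of the theorem now follow from \eqref{Dens} and \eqref{Moments}.
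\end{proof}

\section{Asymptotic Behaviour in the Bulk}

The moments \eqref{Moments} give only the weak limits of $\sigma$ and $\rho$. To use \eqref{Ratio} we need pointwise limits, which we obtain from \eqref{q}.

Write $\tilde A=A/\sqrt N$ and $\tilde B=B/\sqrt N$. For a probability measure $\tau$ let $m_\tau(\zeta)=\int(s-\zeta)^{-1}\tau(ds)$. A matrix in place of $\tau$ stands for its empirical eigenvalue distribution. Let $m_{\tau,t}(\zeta)$ be the unique solution in $\bbC_+$ of $m=m_\tau(\zeta+tm)$. It is the transform of the free convolution of $\tau$ with the semicircle law of variance $t$. Biane \cite{Bi} showed that $m_{\tau,t}$ extends continuously to $\bbR$, that its imaginary part is H\"older continuous uniformly in $\tau$, and that
\begin{equation}\label{Biane}
t\int\frac{\tau(ds)}{|s-\zeta-tm_{\tau,t}(\zeta)|^2}\le1,\qquad |m_{\tau,t}|\le t^{-1/2}.
\end{equation}

\begin{pro}\label{Local}
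Let $D_N$ be deterministic and self-adjoint, and let $h_N$ be the density of the mean empirical distribution of $D_N+\tilde A$. Then $h_N\le C$ for an absolute constant $C$. Suppose that $\|D_N\|\le N^3$, that the empirical distribution of $D_N$ tends to $\tau$, and that $\im m_{\tau,1}(0)>0$. Then $h_N(0)\to\frac1\pi\im m_{\tau,1}(0)$.
\end{pro}

\begin{proof}
The bound is the Wegner estimate of \cite{APSSS}. Separating the trace of $\tilde A$ shows that $h_N$ is the convolution of a positive measure with a Gaussian of variance $2/(\be N^2)$. By the bound, that measure gives mass $O(1/N)$ to intervals of length $1/N$, and so $|h_N'|\le C'N$. It therefore suffices to show that $h_N(s/N)$ tends to the stated constant as a distribution in $s$.

Fix a small $\delta>0$, and put $t=N^{-3\delta}$ and
\[ \mathcal R=\{\zeta:|\re\zeta|\le N^{-\delta},\ N^{-4\delta}\le\im\zeta\le10\}. \]
We use the one-point case of the fixed energy theorem of Landon, Sosoe and Yau \cite[Theorem 2.2]{LSY}. It says that if $W$ is deterministic, $\|W\|\le N^C$ and $c\le\im m_W\le C$ on $\mathcal R$, then the mean density of $W+\sqrt t\,\tilde A$ at $s/N$ equals $\frac1\pi\im m_{W,t}(0)+o(1)$ as a distribution in $s$.

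Take $W=D_N+\sqrt{1-t}\,\tilde A'$, with $\tilde A'$ an independent copy. Gaussian integration by parts and the Poincar\'e inequality (see \cite[Chapter 2]{PS}) show that, uniformly in $D_N$, both
\[ \bbE|m_W-\bbE m_W|\qquad\text{and}\qquad|\bbE m_W-m_{D_N}(\zeta+(1-t)\bbE m_W)| \]
are $O(N^{-1+C\delta})$ on $\mathcal R$. The second bound says that $\bbE m_W(\zeta)$ is this close to $m_{D_N,1-t}(\zeta')$ for an equally close point $\zeta'$. Stieltjes transforms have derivative $O(N^{8\delta})$ near $\mathcal R$. A union bound over a net thus gives $\sup_{\mathcal R}|m_W-m_{D_N,1-t}|\to0$ in probability, if $\delta$ is small enough. By Biane's equicontinuity, $\im m_W-\im m_{\tau,1}\to0$ uniformly on $\mathcal R$, in probability. So $W$ satisfies the hypothesis above with probability tending to one.

Finally, $\zeta=tm_{W,t}(0)$ lies in $\mathcal R$. Indeed $|\zeta|\le\sqrt t$, and $\im\zeta<N^{-4\delta}$ would make the first expression in \eqref{Biane} at least $cN^\delta$. Hence $\im m_{W,t}(0)=\im m_W(\zeta)\to\im m_{\tau,1}(0)$. The exceptional event has probability $O(N^{-1/2})$ for small $\delta$, and on it the conditional density is $O(t^{-1/2})$ by the Wegner estimate. Averaging over $W$ completes the proof.
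\end{proof}

\begin{pro}\label{Unique}
Given $x\in\bbR$ and $\om_0\in\bbC_+$, there is at most one sequence $\om_1,\om_2,\dots$ in $\bbC_+$ such that
\begin{equation}\label{Chain}
-1/\om_\ell=x+\om_{\ell-1}+\om_\ell+\om_{\ell+1}\qquad(\ell\ge1).
\end{equation}
\end{pro}

\begin{proof}
Let $\om,\om'$ be two solutions. Put $w_\ell=(\im\om_\ell\,\im\om'_\ell)^{1/2}$ and $d_\ell=|\om_\ell-\om'_\ell|$. The imaginary part of \eqref{Chain} shows that $|\om_\ell|,|\om_\ell'|<1$ for $\ell\ge1$. With the Cauchy--Schwarz inequality it gives the first of
\[ w_{\ell-1}+w_\ell+w_{\ell+1}\le\frac{w_\ell}{|\om_\ell\om'_\ell|},\qquad \frac{d_\ell}{|\om_\ell\om'_\ell|}\le d_{\ell-1}+d_\ell+d_{\ell+1}, \]
and subtracting the two equations gives the second. Hence $w_\ell d_{\ell+1}-w_{\ell+1}d_\ell$ is non-decreasing, with initial value $c=w_0d_1$.

Suppose that $c>0$. Then $w_\ell\ge c/2$, so $d_\ell/w_\ell\le4/c$. But $d_\ell/w_\ell$ increases by at least $c$ at each step with $\ell\ge1$, a contradiction. So $\om_1=\om_1'$, and \eqref{Chain} determines the remaining terms.
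\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bulk}]
Let $x_N\to x$ with $|x|<\sqrt{12}$, and let $L\ge N$ depend on $N$ arbitrarily. Put $S_L=\tilde A_L-x_N$ and
\[ S_\ell=\tilde A_\ell-x_N-\tilde B_\ell S_{\ell+1}^{-1}\tilde B_\ell^*\qquad(1\le\ell<L). \]
By \eqref{q}, $N^{-1/2}\sigma_L(x_N\sqrt N)$ is the density at zero of the mean empirical distribution of $S_1$.

By the Wegner estimate, the empirical distributions of the $S_\ell^{-1}$ are tight, and hence so are those of the $S_\ell$. Pass to a subsequence along which the latter converge jointly in law. The limits have no atom at zero; let $m_\ell$ be their transforms. A theorem of Silverstein and Bai \cite{SB} says that if independent self-adjoint matrices $W$ and $T$, independent of $\tilde B$, have limiting distributions $\nu$ and $\tau$, then the limiting transform of $W+\tilde BT\tilde B^*$ solves
\[ m=m_\nu\left(\zeta-\int\frac{s\,\tau(ds)}{1+sm}\right). \]
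If $\tilde B$ has $2N$ columns, the integral is doubled. Applying this conditionally on $S_{\ell+1}$ gives, almost surely,
\[ -1/m_\ell(\zeta)=x+\zeta+m_\ell(\zeta)+m_{\ell+1}(m_\ell(\zeta)). \]
So $\om_0=\zeta$, $\om_\ell=m_\ell(\om_{\ell-1})$ solves \eqref{Chain}. By Proposition~\ref{Unique}, all the $m_\ell$ equal one deterministic function $m$, which does not depend on the subsequence.

Let $\om=(-x+i\sqrt{12-x^2})/6$. The constant sequence $\om$ solves \eqref{Chain}, so $m(\om)=\om$. Since $|m|<1$, the map $m$ is not an automorphism of $\bbC_+$. By the Schwarz lemma $|m'(\om)|<1$, and $\om_\ell\to\om$ for every $\zeta$. We now use the conserved quantity of the recursion for planar labelled trees \cite{BDG},
\[ \om_\ell\om_{\ell+1}(x+\om_\ell+\om_{\ell+1})+\om_\ell+\om_{\ell+1}. \]
By \eqref{Chain}, its values at $\ell-1$ and at $\ell$ both equal $\om_\ell-\om_{\ell-1}\om_\ell\om_{\ell+1}$. So it is constant and equal to $\om-\om^3$. Taking $\ell=0$ and $\zeta\to0$ gives $m(0)=\om-\om^3$, whose imaginary part is $\frac19(12-x^2)\im\om$.

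By the Wegner estimate, $\|S_2^{-1}\|\le N^2$ with probability tending to one. Proposition~\ref{Local}, applied conditionally on $S_1-\tilde A_1$, now gives
\[ N^{-1/2}\sigma_L(x_N\sqrt N)\to\frac{12-x^2}{9}\cdot\frac{\im\om}{\pi}. \]

For $\rho$ we use \eqref{q} with $J=[-L,L]$ and $\ell=0$. The Schur complement has an independent term from each side, so its limiting transform $\tilde m(\zeta)$ is the unique fixed point in $\bbC_+$ of
\[ w\mapsto-1/(x+\zeta+w+2m(w)). \]
At $\zeta=0$ this map fixes $\om$, with multiplier $\om^2(1+2m'(\om))$. The multiplier has modulus less than one because $|\om|^2=\frac13$. By the implicit function theorem $\tilde m(0)=\om$, and the corresponding rescaled density tends to $\frac1\pi\im\om$.

Since $x_N$ and $L$ were arbitrary, both limits hold uniformly for $L\ge N$ and locally uniformly in $x$. Uniform bounds on densities survive the weak limit $L\to\infty$, so the same limits hold for the continuous densities $\sigma$ and $\rho$. The theorem follows from \eqref{Ratio}.
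\end{proof}

\section{Asymptotic Behaviour at the Edge}

At the edge we sum the asymptotics of Bender and Canfield over $g$. This requires a bound which is uniform in $g$. We obtain one from the usual reduction of one-face maps to kernels, as in \cite{CMS,CD}.

\begin{pro}\label{Uniform}
There is an absolute constant $C$ such that, for all $g\ge1$ and $n\ge1$,
\[ M_g(n)\le C^gg^{-g/2}\,n^{5(g-1)/2}12^n. \]
\end{pro}

\begin{proof}
Put $h=2g$; we may assume that $h\le n$. Take a one-face map of type $g$, delete leaves repeatedly, and suppress the vertices of degree two. This leaves a kernel with $d$ edges, where $h\le d\le3h-3$. Each rooted kernel contributes $h^{d+1-h}$ to the Wick expansion of $\bbE\Tr A^{2d}$ for a real Gaussian block $A$ of size $h$. This moment is at most $h(Ch)^d$, so there are at most $(Ch)^h$ rooted kernels.

Suppose that the kernel edges come from paths of lengths $l_1,\dots,l_d$ with sum $l$. The deleted trees can be restored in $\frac ln\binom{2n}{n-l}$ ways, and moving the root from the kernel to the map contributes a factor $n/d$. Number the kernel edges so that the first $h$ lie outside a spanning tree. Once the label increments along the tree are chosen, the total increment on each of these $h$ paths is prescribed. So there are at most $3^nC^h(l_1\cdots l_h)^{-1/2}$ labellings.

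Put $k=d-h/2$. Coefficientwise, $\sum_{j\ge1}j^{-1/2}w^j\le2w(1-w)^{-1/2}$, and therefore
\[ \sum_{l_1+\dots+l_d=l}(l_1\cdots l_h)^{-1/2}\le2^h\,[w^{l-d}](1-w)^{-k}\le2^h\,\frac{l^{k-1}}{\Gamma(k)}. \]
Also $\binom{2n}{n-l}\le4^nn^{-1/2}e^{-l^2/2n}$ and $\sum_ll^ke^{-l^2/2n}\le(Cnk)^{k/2}\sqrt n$. So each rooted kernel contributes at most $12^nC^h(Cn/k)^{k/2}$. For large $C$ this increases with $k$ throughout the range $k\le\frac52h-3$. Hence there are at most $C^hh^{-h/4}n^{5h/4-3/2}12^n$ labelled one-face maps. Now apply Theorem~\ref{Labelled} and the inequality $n+2-h\ge2n/h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Edge}]
Restrict $N\sigma$ and $\frac{2N}{\kappa}\rho$ to $E>0$, and let $\sigma^N$ and $\rho^N$ be their images under $z=\kappa\log(E^2/12N)$. By \eqref{Moments},
\[ \int e^{nz/\kappa}\,\sigma^N(dz)=\frac12\sum_gM_g(n)\,12^{-n}N^{2-2g}, \]
and the same holds for $\rho^N$ with an extra factor $(n+2-2g)/\kappa$ in each term. Put
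\[ \Psi(s)=\sum_g2^{g-2}c_g\,s^{(5g-3)/2}. \]
By Proposition~\ref{Uniform} this series converges for all $s\ne0$. By dominated convergence, when $n/\kappa\to s>0$ the two integrals tend to $\Psi(s)/s$ and $\Psi(s)$. Laplace transforms are convex, so they converge at every $s>0$.

By the continuity theorem, $\sigma^N$ and $\rho^N$ converge vaguely to measures $\sigma^\infty$ and $\rho^\infty$ with transforms $\Psi(s)/s$ and $\Psi(s)$. It follows that $\sigma^\infty(dz)=\rho^\infty([z,\infty))\,dz$. Since $\rho/\ga=\be N\sigma$, it remains only to construct $U,V$ and to show that $\rho^\infty$ has density $\varrho_\be$.

We have $\rho^\infty([-r,\infty))\le e\,\Psi(1/r)=O(r^{3/2})$, so $\rho^\infty$ is tempered. Its Fourier transform is the limit of $\Psi(\delta-it)$ as $\delta\downarrow0$. Write $\Psi(s)=\sum_ad_as^{a-1}$, and note that no exponent $a$ is zero or a negative integer. Taking the limit term by term gives
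\begin{equation}\label{Fourier}
\int e^{-itz}\rho^\infty(dz)=\Psi_+(t)+\overline{\Psi_+(-t)},\qquad \Psi_+(t)=\sum_ad_a\,e^{-i\pi(a-1)/2}\,t_+^{a-1},
\end{equation}
where $t_+^{a-1}$ is the usual homogeneous distribution. The distribution $\Psi_+$ vanishes for $t<0$ and agrees with a tempered distribution for $t>0$, so it is tempered.

Consider the termwise transformation
\[ z^{-a}\mapsto e^{-i\pi a/2}\,t_+^{a-1}/\Gamma(a). \]
It takes products to convolutions and $\del_z$ to multiplication by $it$. On each term it is inverted by pairing with $e^{izt}$, for $z\in\bbC_+$. By the definitions of $u$ and $v$, the series $-\sum_ad_a\Gamma(a)z^{-a}$ is $u$ when $\be=2$ and $u+v'$ when $\be=1$, and its image is $i\Psi_+$. So the images of $u$ and $v'$, and hence that of $v$, are tempered distributions supported on $[0,\infty)$.

Apart from finitely many terms, these images converge absolutely and locally uniformly. They therefore satisfy the convolution equations corresponding to \eqref{ODE}. Pairing them with $e^{izt}$ gives holomorphic functions $U,V$ on $\bbC_+$ which satisfy \eqref{ODE}. Watson's lemma gives the expansions $u$ and $v$. By \eqref{Fourier} and Fourier inversion, $\rho^\infty$ is the distributional boundary value of $\frac1\pi\im U$ if $\be=2$, and of $\frac1\pi\im(U+V')$ if $\be=1$.

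By the Painlev\'e property, $U$ extends meromorphically to $\bbC$, with principal part $(z-z_0)^{-2}$ at each pole. A real pole would put a derivative of a point mass into the positive measure $\rho^\infty$ for $\be=2$, which is impossible. Next, $V=-2\chi'/\chi$ with $\chi''=\frac34U\chi$. So $V$ is meromorphic near $\bbR$, and $V'$ has principal part $2(z-z_0)^{-2}$ at any pole. The same argument with $\be=1$ excludes real poles of $V$. Hence $\rho^\infty$ has the density $\varrho_\be$.
\end{proof}

\end{document}
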